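\documentclass[11pt,a4paper]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\XC}{\mathcal{X}}
\newcommand{\YC}{\mathcal{Y}}
\newcommand{\ZC}{\mathcal{Z}}
\newcommand{\QC}{\mathcal{Q}}
\newcommand{\PC}{\mathcal{P}}
\newcommand{\MC}{\mathcal{M}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\dist}{\mathrm{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{example*}{Example}
\newtheorem*{asDom}{Assumption (Dom)}
\newtheorem*{asSC}{Assumption (SC)}
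\newtheorem*{asCon}{Assumption (Con)}
\newtheorem*{asRk}{Assumption (Rk)}
\numberwithin{equation}{section}

\title{Optimal Transport between Smooth Densities:\\
Sharp Adaptation to Lower Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Two properties are known to speed up the estimation of an optimal transport (OT)
cost from $n$ observations: smoothness of the densities, and a low dimension of
one of the measures, which leads to \emph{lower complexity adaptation}.
Hundrieser, Staudt, and Munk asked how far the two effects can be combined. We
answer this question for positive $s$-H\"older densities on compact manifolds of
dimensions $d\le D$. If the mixed Hessian of the cost has rank at least
$d-\kappa$, we construct an estimator whose convergence rate has the exponent
\[
 \min\Big\{\frac12,\ \frac{2(s+1)}{2s+d},\
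 \frac{2(s+1)+2(D-d)/\kappa}{2s+D}\Big\}.
\]
For all $s,d,D,\kappa$, this exponent is minimax optimal in the worst case over
such costs and spaces. Hence the larger dimension is irrelevant if $\kappa\le4$,
and can govern the rate if $\kappa\ge5$. No regularity of an OT map is needed,
nor even its existence. For $s>d/2-2$, we obtain central limit theorems centered
at the population cost, in particular for the squared Wasserstein distance on any
closed connected Riemannian manifold. The proofs rest on a multiscale Poincar\'e
inequality for nonsmooth potentials and on an iteration that moves all sampling
error to the space of lower dimension.
\end{abstract}

\section{Introduction}

Optimal transport (OT) quantifies the difference between two probability measures
by the least effort needed to rearrange one into the other \citep{villani}. For
measures $\mu$ and $\nu$ on compact spaces $\XC$ and $\YC$ and a continuous cost
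$c\colon\XC\times\YC\to\RR$, this effort is
\[
 T_c(\mu,\nu):=\min_{\pi}\int c\dif\pi ,
\]
where $\pi$ runs over the couplings of $\mu$ and $\nu$. In data analysis, the
measures are only seen through independent i.i.d.\ samples $X_1,\dots,X_n\sim\mu$
and $Y_1,\dots,Y_n\sim\nu$. One then wants to know how accurately $T_c(\mu,\nu)$
can be estimated, and when it admits confidence intervals of length $n^{-1/2}$.

The main obstacle is the curse of dimensionality \citep{dudley,fournier}. For
smooth costs on $\RR^D$ with $D\ge5$, the OT cost between the empirical measures
$\hat\mu_n$ and $\hat\nu_n$ converges at the rate $n^{-2/D}$, and no estimator is
faster by more than a logarithmic factor \citep{chizat,manoleweed}. Its
fluctuations are of order $n^{-1/2}$ \citep{delbarrio}, so the problem lies in the
bias. Two kinds of structure are known to reduce it.

The first is a low intrinsic dimension. \citet{hsm} discovered that it suffices
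for \emph{one} of the measures to have this property, and named the phenomenon
\emph{lower complexity adaptation} (LCA). If $\XC$ is a compact manifold of
dimension $d\ge5$ and $c$ is Lipschitz and semi-concave in its first argument,
they proved\footnote{The notation $a\lesssim b$ means $a\le Cb$, where $C$ may
depend on the spaces, the cost, and the smoothness class, but not on $n$, on the
measures, or on the potentials and scales under consideration.}
\begin{equation}\label{eq:hsm}
 \EE\big|T_c(\hat\mu_n,\hat\nu_n)-T_c(\mu,\nu)\big|\lesssim n^{-2/d}
\end{equation}
for arbitrary $\YC$. The principle has since been extended to unbounded settings
\citep{staudt} and to entropic OT \citep{groppe,stromme}.

The second is smoothness. A positive $s$-H\"older density on $[0,1]^D$, $D\ge3$,
can be estimated in Wasserstein distance at the rate $n^{-(s+1)/(2s+D)}$
\citep{weedberthet}, and the use of smoothness for OT maps and costs was developed
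by \citet{hutter} and \citet{deb}. For the quadratic cost between two such
densities, \citet{plugin} found estimators $\tilde T_n$ with
\begin{equation}\label{eq:plugin}
 \EE\big|\tilde T_n-T_c(\mu,\nu)\big|\lesssim n^{-1/2}+n^{-2(s+1)/(2s+D)},
\end{equation}
together with an efficient central limit theorem for $s>D/2-2$. This theory,
including its later developments \citep{balakrishnan,kono}, relies on a
bi-Lipschitz OT map. No such map exists between spaces of different dimensions.
Even in equal dimensions, the OT map between smooth densities can be discontinuous
on non-convex domains \citep{caffarelli} and on manifolds with some negative
curvature \citep{loeper}.

The bound \eqref{eq:hsm} ignores smoothness, while \eqref{eq:plugin} ignores the
smaller dimension. \citet[Section~5]{hsm} close their article by asking in how far
estimators that exploit smooth densities on Riemannian manifolds are also subject
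to LCA. The present work answers this question.

\begin{example*}
Let $\mu$ and $\nu$ have positive Lipschitz densities on a closed connected
five-dimensional submanifold of $\RR^{100}$ and on the unit ball of $\RR^{100}$,
respectively, and let $c$ be the quadratic cost. Then \eqref{eq:hsm} gives the
rate $n^{-2/5}$, and \eqref{eq:plugin} would give $n^{-2/51}$ if it applied. The
estimator constructed below converges at the rate $n^{-1/2}$ and is asymptotically
normal around $T_c(\mu,\nu)$.
\end{example*}

To describe the general result, let $\XC$ and $\YC$ be known compact manifolds of
dimensions $d\le D$, and let both densities be $s$-H\"older and bounded away from
zero. Suppose that the $d\times D$ matrix $\nabla^2_{xy}c$ has rank at least
$d-\kappa$ everywhere, and put
\begin{equation}\label{eq:beta}
 \beta_1:=\frac{2(s+1)}{2s+d},\qquad
 \beta_2:=\frac{2(s+1)+2(D-d)/\kappa}{2s+D},\qquad
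 \beta:=\min\{\tfrac12,\beta_1,\beta_2\},
\end{equation}
with $\beta_2:=\infty$ for $\kappa=0$. We construct an estimator $\hat T_n$ with
\[
 \EE\big|\hat T_n-T_c(\mu,\nu)\big|\lesssim n^{-\beta},
\]
up to a logarithmic factor in one borderline case (Theorem~\ref{thm:rank}).
Conversely, for all $s,d,D,\kappa$ there are spaces and a cost of this type for
which no estimator improves on $n^{-\beta}$ by more than a power of $\log n$
(Theorem~\ref{thm:lower}).

The number $\beta_2$ is a weighted mean of $\beta_1$ and $2/\kappa$, and it tends
to $2/\kappa$ as $D\to\infty$. This produces a sharp transition. For $\kappa\le4$,
the rate is \eqref{eq:plugin} with $D$ replaced by $d$, so smoothness and LCA
combine without any loss. If $\XC$ is connected and $s>d/2-2$, we also obtain a
central limit theorem (Corollary~\ref{cor:lca}). For $\kappa\ge5$, on the other
hand, LCA can fail once $s$ and $D$ are large. When $d=D$, our upper bounds hold
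for all Lipschitz and semi-concave costs, which removes the regularity of the OT
map from \eqref{eq:plugin}.

The difficulty is that the bandwidth $n^{-1/(2s+d)}$ suited to $\XC$ can be far
smaller than the spacing of the sample in $\YC$. A density estimator for $\nu$ with
this bandwidth is then inconsistent, and it need not be positive. We therefore
estimate $\nu$ only crudely, and correct for the error by repeatedly changing the
marginal on $\XC$. Each correction involves only integrals of $\nu$ over thin tubes
around the fibers of a known transport plan, and the rank of $\nabla^2_{xy}c$
controls their variance. To convert this into a bound for the OT cost, we prove a
Poincar\'e inequality that holds at every scale for arbitrary semi-concave
potentials (Proposition~\ref{prop:poincare}). Global stability estimates without
regularity are known from \citet{delalande}, and sharp versions are given by
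\citet{letrouit} and \citet{wang}. Our argument needs a local version on cells that
adapt to the singularities of the potential.

Section~\ref{sec:general} contains the estimator and a general risk bound. In
Section~\ref{sec:applications}, we apply it under rank conditions, to Wasserstein
distances on Riemannian manifolds, and to possibly discontinuous OT maps. The lower
bounds are the subject of Section~\ref{sec:lower}, and
Section~\ref{sec:discussion} lists limitations and open problems. The Poincar\'e
inequality and two auxiliary constructions are deferred to the appendices.

\section{Smooth Lower Complexity Adaptation}\label{sec:general}

As in \citet{hsm}, we describe the spaces by parameterizations over convex sets. A
convex body is a compact convex set with non-empty interior.

\begin{asDom}
The space $\XC=\bigcup_{i=1}^I g_i(U_i)$ is a subset of a smooth $d$-dimensional
manifold, where the $U_i\subset\RR^d$ are convex bodies, $g_i$ is a smooth
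diffeomorphism defined on a neighborhood of $U_i$, and the sets
$g_i(\mathrm{int}\,U_i)$ are disjoint. The space $\YC$ has the same form with
finitely many convex bodies $V_l\subset\RR^D$, where $D\ge d\ge1$.
\end{asDom}

This covers convex bodies and, by smooth triangulation, all compact manifolds with
or without boundary. We call the sets $g_i(U_i)$ \emph{patches} and compute in
their coordinates without further notice. On either space, $\lambda$ denotes the
measure that equals Lebesgue measure in these coordinates. Densities, the norms
$\|\cdot\|_1,\|\cdot\|_2,\|\cdot\|_\infty$, and the inner product
$\langle\cdot,\cdot\rangle$ refer to $\lambda$.

For $s>0$ and $L\ge1$, the class $\PC_s(\XC,L)$ consists of the probability
measures whose density is at least $1/L$ and has $s$-H\"older norm at most $L$ on
each patch. The latter means that the derivatives up to order $k=\lceil s\rceil-1$
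are bounded by $L$, and that those of order $k$ are $(s-k)$-H\"older with constant
$L$. Using a Riemannian volume in place of $\lambda$ would only change $L$. All
risk bounds below are uniform over $\mu\in\PC_s(\XC,L)$ and $\nu\in\PC_s(\YC,L)$,
whose densities we denote by $p$ and $q$.

\begin{asSC}
The cost $c$ is continuous, and there is $\Lambda>0$ such that, for all $y\in\YC$
and on each patch of $\XC$, the function $c(\cdot,y)$ is $\Lambda$-Lipschitz and
$c(\cdot,y)-\Lambda|\cdot|^2/2$ is concave.
\end{asSC}

For limit laws and OT maps, we also need $\XC$ to be connected in the following
sense. It holds for convex bodies and for connected compact manifolds with or
without boundary.

\begin{asCon}
Every continuous $w\colon\XC\to\RR$ that is Lipschitz on each patch satisfies
$\|w-\bar w\|_1\lesssim\|\nabla w\|_1$, where $\bar w$ is the mean of $w$.
\end{asCon}

\subsection{Duality and Tubes}

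We write $f^c(y)=\inf_x c(x,y)-f(x)$, and likewise for functions on $\YC$. A
function on $\XC$ is $c$-concave if it is the $c$-transform of a bounded function.
In this case $f=f^{cc}$, and $f$ inherits continuity and the two properties in
(SC) from $c$. Its \emph{slack} and its \emph{gap} are
\[
 S_f(x,y):=c(x,y)-f(x)-f^c(y),\qquad
 \gap(f):=T_c(\mu,\nu)-\int f\dif\mu-\int f^c\dif\nu .
\]
The slack is non-negative and bounded uniformly in $f$. By Kantorovich duality
\citep[Theorem~5.10]{villani}, any two measures of equal finite mass have an optimal
plan and a $c$-concave \emph{optimal potential}, whose slack vanishes almost
everywhere under this plan. We fix such a pair $(\pi_*,f_*)$ for $\mu$ and $\nu$,
so that $\gap(f)=\int S_f\dif\pi_*$.

The space $\YC$ enters our bounds through its dimension and one geometric quantity.
For $x$ in a patch of $\XC$, $z\in\RR^d$, and $r>0$, the \emph{tube} $A(x,z,r)$ is
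the set of all $y\in\YC$ such that $\nabla_xc(x',y)$ exists and is within distance
$r$ of $z$ at some interior point $x'$ of this patch with $|x'-x|\le r$. Let
\[
 \Theta(r,h):=\sup_{x,z,B}\ h^{-D}\,\lambda\big(A(x,z,r)\cap B\big),
\]
where $B$ ranges over the intersections of the sets $V_l$ with balls of radius $h$.
We set $J:=\lceil\log_2n\rceil$ and
\begin{equation}\label{eq:rho}
\begin{aligned}
 \varepsilon_n^2(r)&:=\min\bigg\{\frac{r^{-d}}n,\
 \inf_{r\le h\le1}\Big(h^{2s}
 +\frac{h^{-d}+\min\{h^{-D},\,r^{-d}\Theta(r,h)\}}{n}\Big)\bigg\},\\
 \rho_n&:=\sum_{j=0}^J2^{-j}\varepsilon_n(2^{-j}).
\end{aligned}
\end{equation}
Note that $\rho_n\ge\varepsilon_n(1)=n^{-1/2}$.

\begin{theorem}[General smooth LCA]\label{thm:general}
Assume \textup{(Dom)} and \textup{(SC)}. There are estimators $\hat T_n$ and
$\hat f_n$, the latter $c$-concave, such that
\begin{equation}\label{eq:general}
 \EE\big|\hat T_n-T_c(\mu,\nu)\big|+\EE\,\gap(\hat f_n)\lesssim n^{-1/2}+\rho_n^2 .
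\end{equation}
If \textup{(Con)} holds as well, then $\EE\,\gap(\hat f_n)\lesssim\rho_n^2$, the
potential $f_*$ is unique up to a constant, and
\begin{equation}\label{eq:linear}
 \EE\,\Big|\hat T_n-\frac1n\sum_{i=1}^n\big(f_*(X_i)+f_*^c(Y_i)\big)\Big|
 \lesssim\rho_n^2+n^{-1/2}\rho_n^{1/(d+1)} .
\end{equation}
In particular, \textup{(Con)} and $\rho_n^2=o(n^{-1/2})$ imply
\begin{equation}\label{eq:clt}
 \sqrt n\,\big(\hat T_n-T_c(\mu,\nu)\big)\xrightarrow{\ \mathcal D\ }
 \mathcal N\big(0,\ \mathrm{Var}_\mu f_*+\mathrm{Var}_\nu f_*^c\big),
\end{equation}
and the limiting variance can be estimated consistently.
\end{theorem}

The variance in \eqref{eq:clt} is the one that \citet{plugin} identify as the
efficiency bound in their setting. The next two subsections prove the theorem.

\subsection{Dual Step: Stability at Every Scale}

For a $c$-concave $f$, the function $F:=(\Lambda+1)|\cdot|^2/2-f$ is $1$-strongly
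convex on each patch, and its gradient lies in a cube $[-R,R)^d$ that does not
depend on $f$. Divide this cube into $2^{jd}$ dyadic subcubes. Their preimages
under $\nabla F$ within the interior of each patch, omitting null sets, form a
partition $\ZC_j(f)$ of almost all of $\XC$ into \emph{phase cells}. These
partitions are nested, $\ZC_0(f)$ consists of the patches, and
$\#\ZC_j(f)\le I2^{jd}$. Strong convexity gives
$|x-x'|\le|\nabla F(x)-\nabla F(x')|$, and therefore
\begin{equation}\label{eq:diam}
 \mathrm{diam}\big\{(x,\nabla f(x)):x\in Z\big\}\lesssim2^{-j}
 \qquad\text{for }Z\in\ZC_j(f).
\end{equation}
This way of parameterizing the graph of $\nabla f$ is due to \citet{minty}; see
\citet{mpw} for its use in OT. Let $P_j$ be the operator that averages a function
over the cells of $\ZC_j(f)$.

Phase cells can be thin and need not be convex. They nevertheless obey a Poincar\'e
inequality with the same scaling as cubes of side $2^{-j}$, in which the integrated
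slack takes the place of the Dirichlet energy.

\begin{proposition}[Poincar\'e inequality on phase cells]\label{prop:poincare}
Assume \textup{(Dom)} and \textup{(SC)}. Let $f$ and $f'$ be $c$-concave, and let
$\pi$ be a finite measure on $\XC\times\YC$ such that $S_{f'}=0$ holds $\pi$-a.e.\
and the first marginal of $\pi$ has a density of at least $1/(2L)$. Put $w:=f'-f$
and $\EC:=\int S_f\dif\pi$.
\begin{enumerate}
\item[$(i)$] It holds that $\nabla_xc(x,y)=\nabla f'(x)$ for $\pi$-a.e.\ $(x,y)$,
and $\|\nabla w\|_1\lesssim\sqrt\EC$.
\item[$(ii)$] For all $j\ge0$ and $\delta\in(0,1/2]$, there is a function $w_j$
that is constant on each cell of $\ZC_j(f)$ such that $|w-w_j|\le R_1+R_2$, where
\[
 \|R_1\|_1\lesssim\EC\log(1/\delta)+\delta
 \qquad\text{and}\qquad
 \|R_2\|_2\lesssim2^{-j}\sqrt\EC .
\]
\end{enumerate}
\end{proposition}

The proof is given in Appendix~\ref{app:poincare}. It does not use that $d\le D$.
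We apply the result in the following dual form, where $\chi:=0$ if (Con) is assumed
and $\chi:=1$ otherwise.

\begin{lemma}[Multiscale pairing]\label{lem:pairing}
In the setting of Proposition~\ref{prop:poincare}, every bounded $e\colon\XC\to\RR$
with $\int e\dif\lambda=0$ satisfies
\[
 |\langle w,e\rangle|\lesssim\sqrt\EC\,\sum_{j=0}^J2^{-j}\|P_je\|_2
 +\|e\|_\infty\big(J^2\EC+2^{-J}\big)+\chi\|P_0e\|_2 .
\]
\end{lemma}

\begin{proof}
Take $w_j$ from Proposition~\ref{prop:poincare}$(ii)$ with $\delta=4^{-J}$. Since
the partitions are nested,
\[
 \langle w,e\rangle=\langle w-\bar w,P_0e\rangle
 +\sum_{j=0}^{J-1}\langle w-w_j,(P_{j+1}-P_j)e\rangle+\langle w-P_Jw,e\rangle .
\]
The $j$-th summand is bounded by $\|R_2\|_2\|P_{j+1}e\|_2+2\|R_1\|_1\|e\|_\infty$.
The last term is $\lesssim2^{-J}\|e\|_\infty$ by \eqref{eq:diam}, because $w$ is
Lipschitz on each patch. The first term is $\lesssim\|w-\bar w\|_1\|P_0e\|_2$, as
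there are only $I$ patches. Here $\|w-\bar w\|_1\lesssim1$ in general, and
$\|w-\bar w\|_1\lesssim\sqrt\EC$ under (Con) by
Proposition~\ref{prop:poincare}$(i)$.
\end{proof}

\subsection{Primal Step: Moving the Error to the Smaller Space}

The estimator is motivated by the following observation. Suppose that we know a
measure $\nu^+$ that is slightly larger than $\nu$, and an optimal plan between
some measure on $\XC$ and $\nu^+$. Send the surplus $\nu^+-\nu$ back to $\XC$ along
this plan, add it to $\mu$, and solve the OT problem between the result and
$\nu^+$. We will see that this step contracts the integrated slack of $f_*$. It is
a form of mirror descent under relative smoothness \citep{bauschke,lu}, with the
mirror map $f\mapsto-\int f^c\dif\nu^+$. Only a measure on $\XC$ has to be
estimated in each step. As in stochastic convex optimization \citep{shalev}, fresh
data for each step make uniform convergence bounds unnecessary.

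\paragraph{Local polynomials.}
For $h\in(0,1]$, let $\QC_h$ be the partition of $\YC$ into the Voronoi cells of a
maximal $h$-separated subset of each $V_l$. Every cell lies in a ball of radius $h$
and contains a ball of radius $\gtrsim h$. Let $\Pi_h$ be the orthogonal projection
onto the functions that are polynomials of degree less than $\lceil s\rceil$ on each
cell. By scaling and the equivalence of norms in finite dimensions, such a
polynomial satisfies $\sup_Q|P|\lesssim h^{-D/2}\|P\|_{L^2(Q)}$ for $Q\in\QC_h$.
Together with $\int_Q(\Pi_hk)^2=\int_Qk\,\Pi_hk$, this shows that $\Pi_h$ is bounded
on $L^\infty$ uniformly in $h$ and, using Taylor's theorem for the second bound,
that
\begin{equation}\label{eq:proj}
 \|\Pi_hk\|_2^2\lesssim h^{-D}\sum_{Q\in\QC_h}\Big(\int_Q|k|\dif\lambda\Big)^2,
 \qquad\|\Pi_hq-q\|_\infty\lesssim h^s .
\end{equation}
We use the same notation on $\XC$, where \eqref{eq:proj} holds with $d$ in place of
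$D$. Let $\Pi_0$ be the identity. We set $h_j:=0$ if the minimum defining
$\varepsilon_n^2(2^{-j})$ is attained by its first entry. Otherwise, $h_j$ attains
the infimum in \eqref{eq:rho} up to a factor two.

\paragraph{The estimator.}
We may assume that $n$ is large. From the first $\lfloor n/2\rfloor$ pairs
$(X_i,Y_i)$, form a pilot block of size $\lfloor n/4\rfloor$ and further disjoint
blocks $\mathcal B_0,\dots,\mathcal B_{J-1}$ of sizes
$n_t:=\lfloor n/(8(J-t)^2)\rfloor$. Let $\hat p$ and $\hat q$ be the histograms of
the pilot block on the partitions $\QC_h$ with $h=n^{-1/(4D)}$. Put $\eta:=J^{-3}$,
let $\nu^+$ have the density $q^+:=\hat q+\eta^2$, and define
\[
 \MC:=\Big\{m\colon\XC\to\RR\ \Big|\ \|m-\hat p\|_\infty\le\eta,\
 \int m\dif\lambda=\nu^+(\YC)\Big\}.
\]
If $\min\hat p\le\eta$, we return any fixed $c$-concave function. Otherwise, we
start from $m_0:=\hat p+\eta^2\lambda(\YC)/\lambda(\XC)\in\MC$. Given $m_t\in\MC$,
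let $\pi_t$ and $f_t$ be an optimal plan and potential between $m_t\lambda$ and
$\nu^+$. For $t<J$, $0\le j\le J$, and $Z\in\ZC_j(f_t)$, let $k_Z(y):=\pi_t(Z\,|\,y)$
be the conditional probability of $Z$ given $y$, and let $\hat a_j$ be the function
with the value
\[
 \frac1{\lambda(Z)}\bigg(\int_Zm_t\dif\lambda
 +\frac1{n_t}\sum_{i\in\mathcal B_t}
 \big(\Pi_{h_j}\one_Z(X_i)-\Pi_{h_j}k_Z(Y_i)\big)\bigg)
\]
on $Z$. With the weights $b_0:=\sqrt n\rho_n\ge1$ and $b_j:=2^{-j}$ for $j\ge1$, and
with $P_j$ referring to $f_t$, choose
\begin{equation}\label{eq:update}
 m_{t+1}\in\operatorname*{arg\,min}_{m\in\MC}\ \sum_{j=0}^Jb_j\|P_jm-\hat a_j\|_2 .
\end{equation}
A minimizer exists, since the objective depends on finitely many integrals of $m$
that range over a compact set. All selections are understood to be measurable. The
output is $\hat f_n:=f_J$.

Finally, we use cross-fitting \citep{schick}. Repeat the construction on the other
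half of the data, let $f^{(i)}$ be the one of the two outputs whose half does not
contain $(X_i,Y_i)$, and set
\begin{equation}\label{eq:That}
 \hat T_n:=\frac1n\sum_{i=1}^n\Big(f^{(i)}(X_i)+(f^{(i)})^c(Y_i)\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
\emph{Step 1: the ideal update.}
The histograms have a bias $\lesssim n^{-\min\{s,1\}/(4D)}$, and their cells have
measure $\gtrsim n^{-1/4}$. By Hoeffding's inequality, the event
\[
 \|\hat p-p\|_\infty\le\eta^2,\qquad\|\hat q-q\|_\infty\le\eta^2
\]
fails with probability $\lesssim1/n\le\rho_n^2$. Since gaps are bounded, we can
condition on a pilot block in this event during Steps 1--3. Then every $m\in\MC$
takes values in $[1/(2L),2L]$, and $\omega:=1-q/q^+$ satisfies
$0\le\omega\le2L\eta^2\le\eta$. Consider the positive measure
\[
 \tilde\pi_t:=\pi_*+\omega(y)\,\pi_t .
\]
Its second marginal is $\nu^+$. Its first marginal has a density $\tilde m_t$ with
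$0\le\tilde m_t-p\le4L^2\eta^2$, so $\tilde m_t\in\MC$. For every cell $Z$,
\begin{equation}\label{eq:ideal}
 \int_Z\tilde m_t\dif\lambda=\int_Zm_t\dif\lambda+\mu(Z)-\int k_Z\dif\nu .
\end{equation}

\emph{Step 2: the sampling error.}
Let $\EE_t$ denote expectation conditional on the blocks preceding $\mathcal B_t$.
We claim that
\begin{equation}\label{eq:noise}
 \EE_t\|\hat a_j-P_j\tilde m_t\|_2^2\lesssim(J-t)^2\,\varepsilon_n^2(2^{-j}).
\end{equation}
Write $r=2^{-j}$ and $h=h_j$. By \eqref{eq:ideal}, the left side is the sum over
$Z\in\ZC_j(f_t)$ of $1/\lambda(Z)$ times the mean squared error of a sample mean as
an estimator of $\mu(Z)-\int k_Z\dif\nu$. We first treat the contribution of the
$Y_i$. We have $0\le k_Z\le1$, $\sum_Zk_Z=1$ a.e., and
\[
 \int k_Z\dif\lambda\le L\int k_Z\dif\nu^+=L\int_Zm_t\dif\lambda\lesssim\lambda(Z).
\]
If $h=0$, there is no bias and the variance is $\lesssim\lambda(Z)/n_t$. The
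contribution is thus $\lesssim r^{-d}/n_t$. If $h>0$, the bias is
$|\langle k_Z,\Pi_hq-q\rangle|\lesssim h^s\lambda(Z)$, which contributes
$\lesssim h^{2s}$. By \eqref{eq:proj}, the variances contribute at most a constant
times
\begin{equation}\label{eq:trace}
 \frac1{n_t}\sum_Z\sum_{Q\in\QC_h}\frac{\big(\int_Qk_Z\dif\lambda\big)^2}{h^D\lambda(Z)} .
\end{equation}
We bound one of the two factors in the numerator in two ways. The bound
$\int_Qk_Z\dif\lambda\lesssim\lambda(Z)$ shows that \eqref{eq:trace} is
$\lesssim h^{-D}/n_t$. Next, Proposition~\ref{prop:poincare}$(i)$ gives
$\nabla_xc(x,y)=\nabla f_t(x)$ for $\pi_t$-a.e.\ $(x,y)$. By \eqref{eq:diam}, the
function $k_Z$ therefore vanishes a.e.\ outside a bounded number of tubes of radius
$r$. Hence $\int_Qk_Z\dif\lambda\lesssim h^D\Theta(r,h)$, and \eqref{eq:trace} is
also $\lesssim r^{-d}\Theta(r,h)/n_t$.

For the $X_i$, the same arguments with $\one_Z$ in place of $k_Z$ give $r^{-d}/n_t$
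if $h=0$, and $h^{2s}+h^{-d}/n_t$ if $h>0$. Since $n/n_t\lesssim(J-t)^2$, this proves
\eqref{eq:noise}.

Now let $e_t:=m_{t+1}-\tilde m_t$, which has integral zero and satisfies
$\|e_t\|_\infty\le2\eta$. Put
\[
 N_t:=\sum_{j=0}^Jb_j\|P_je_t\|_2,\qquad\xi_t:=2^{-J}+\chi\|P_0e_t\|_2 .
\]
As $\tilde m_t$ is feasible in \eqref{eq:update}, we have
$N_t\le2\sum_jb_j\|\hat a_j-P_j\tilde m_t\|_2$. Minkowski's inequality,
\eqref{eq:noise}, and $b_0\varepsilon_n(1)=\rho_n$ yield
$\EE_tN_t^2\lesssim(J-t)^2\rho_n^2$. Because $\|P_0e_t\|_2\le N_t/b_0$, it follows
that
\begin{equation}\label{eq:Nt}
 \EE_t\big[N_t^2+\xi_t\big]\lesssim(J-t)^2\big(\rho_n^2+\chi n^{-1/2}\big).
\end{equation}

\emph{Step 3: contraction.}
Abbreviate $S_t:=S_{f_t}$ and $S_*:=S_{f_*}$, and define
\[
 \Delta_t:=\int S_*\dif\pi_t+\int S_t\dif\pi_*,\qquad\EC_t:=\int S_t\dif\pi_{t+1}.
\]
The measures $\pi_{t+1}$ and $\tilde\pi_t$ have the same second marginal, so
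$\int(S_f-S_{t+1})\dif(\pi_{t+1}-\tilde\pi_t)=\langle f_{t+1}-f,e_t\rangle$ for each
$c$-concave $f$. Since $S_{t+1}$ vanishes $\pi_{t+1}$-a.e.\ and
$\tilde\pi_t\ge\pi_*$, we get
\[
 \int S_f\dif\pi_{t+1}+\int S_{t+1}\dif\pi_*
 \le\int S_f\dif\pi_*+\eta\int S_f\dif\pi_t+\langle f_{t+1}-f,e_t\rangle .
\]
The choices $f=f_t$ and $f=f_*$ give
\begin{align}
 \EC_t&\le\Delta_t+\langle f_{t+1}-f_t,e_t\rangle,\label{eq:rec1}\\
 \Delta_{t+1}&\le\eta\Delta_t+\langle f_{t+1}-f_t,e_t\rangle
 -\langle f_*-f_t,e_t\rangle.\label{eq:rec2}
\end{align}
Apply Lemma~\ref{lem:pairing} with $f=f_t$, once for $(f',\pi)=(f_{t+1},\pi_{t+1})$
and once for $(f',\pi)=(f_*,\pi_*)$. As $\eta J^2=1/J$, we obtain
\[
 |\langle f_{t+1}-f_t,e_t\rangle|\lesssim\sqrt{\EC_t}\,N_t+\frac{\EC_t}J+\xi_t,
 \qquad
 |\langle f_*-f_t,e_t\rangle|\lesssim\sqrt{\Delta_t}\,N_t+\frac{\Delta_t}J+\xi_t .
\]
For large $n$, Young's inequality turns \eqref{eq:rec1} into
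$\EC_t\lesssim\Delta_t+N_t^2+\xi_t$, and then \eqref{eq:rec2} into
\[
 \Delta_{t+1}\le\tfrac12\Delta_t+C\big(N_t^2+\xi_t\big).
\]
We iterate this inequality and use $\Delta_0\lesssim1$, $\gap(f_J)\le\Delta_J$, and
\eqref{eq:Nt} to find
\[
 \EE\,\gap(\hat f_n)\lesssim2^{-J}+\big(\rho_n^2+\chi n^{-1/2}\big)\sum_{k\ge1}k^22^{-k}
 \lesssim\rho_n^2+\chi n^{-1/2}.
\]

\emph{Step 4: the cost.}
Conditional on one half of the data, the summands of \eqref{eq:That} from the other
half are i.i.d., uniformly bounded, and have mean $T_c(\mu,\nu)-\gap(f^{(i)})$. This
proves \eqref{eq:general}.

Assume (Con), let $f$ be $c$-concave, and put $w=f_*-f$. By
Proposition~\ref{prop:poincare}$(i)$, we have $\|w-\bar w\|_1\lesssim\gap(f)^{1/2}$.
Since $w$ is Lipschitz on convex bodies, $|w-\bar w|$ is at least half of its
maximum on a set of measure $\gtrsim\|w-\bar w\|_\infty^d$. Thus
\[
 \|w-\bar w\|_\infty\lesssim\gap(f)^{1/(2d+2)},
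\]
which implies the uniqueness of $f_*$. The $c$-transform does not increase uniform
distances, so $f(x)+f^c(y)-f_*(x)-f_*^c(y)$ is bounded by $2\|w-\bar w\|_\infty$ in
absolute value. Its mean under $\mu\otimes\nu$ is $-\gap(f)$. Conditioning as before
and applying Jensen's inequality gives \eqref{eq:linear}, and \eqref{eq:clt} follows
from the classical central limit theorem. The same uniform bound shows that the
sample variance of the summands in \eqref{eq:That} is consistent.
\end{proof}

\section{Applications and Examples}\label{sec:applications}

By Theorem~\ref{thm:general}, convergence rates follow from volume bounds for tubes.
These depend on the cost and the spaces only, and not on the solution of any OT
problem.

\subsection{Optimal Transport under a Rank Condition}

The following condition, with an integer $0\le\kappa\le d$, implies (SC). For
$\kappa=0$, it is the usual non-degeneracy condition for OT between unequal
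dimensions \citep{mccannpass}.

\begin{asRk}
The cost is continuous. For all $i$ and $l$, the gradient $\nabla_xc$ exists and
extends to a $C^1$ map on a neighborhood of $U_i\times V_l$, and its derivative with
respect to $y$ has rank at least $d-\kappa$ on $U_i\times V_l$.
\end{asRk}

\begin{theorem}[Rates under a rank condition]\label{thm:rank}
Assume \textup{(Dom)} and \textup{(Rk)}. With the exponents from \eqref{eq:beta},
\[
 \rho_n^2\lesssim n^{-\min\{1,\beta_1,\beta_2\}}
 \qquad\text{and}\qquad
 \EE\big|\hat T_n-T_c(\mu,\nu)\big|\lesssim n^{-\beta}.
\]
Here, a factor $(\log n)^2$ has to be added to both bounds if $D>d$ and
$\kappa(s+1)=2s+d$, and to the first bound if $d=2$. If $d=D$, the bounds for
$\kappa=0$ hold under \textup{(SC)} in place of \textup{(Rk)}.
\end{theorem}

\begin{proof}
We first show that
\begin{equation}\label{eq:tube}
 \Theta(r,h)\lesssim(r/h)^{d-\kappa}\qquad\text{for }0<r\le h\le1 .
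\end{equation}
The tube $A(x,z,r)$ lies in $\{y:|\nabla_xc(x,y)-z|\le Cr\}$. Near any point of
$U_i\times V_l$, some $d-\kappa$ components of $\nabla_xc(x,y)$ and some
$D-d+\kappa$ coordinates of $y$ form a map into $\RR^D$ whose derivative in $y$ is
invertible. On a neighborhood of this point, the map is bi-Lipschitz in $y$,
uniformly in $x$. It sends the part of the tube inside a ball of radius $h$ into a
box of volume $\lesssim r^{d-\kappa}h^{D-d+\kappa}$. By compactness, this proves
\eqref{eq:tube} for all $h$ up to some $h_0>0$. Larger balls are covered by a bounded
number of balls of radius $h_0$.

We now sum over the dyadic scales $r$ in \eqref{eq:rho}. Let $r_1:=n^{-1/(2s+d)}$.
For $r\ge r_1$, we use $r\varepsilon_n(r)\le r^{1-d/2}n^{-1/2}$. Up to a constant,
these terms sum to at most $n^{-1/2}$ for $d=1$, to $n^{-1/2}\log n$ for $d=2$, and
to $r_1^{s+1}=n^{-\beta_1/2}$ for $d\ge3$. If $\kappa=0$ or $d=D$, the choice $h=r_1$
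gives $\varepsilon_n(r)\lesssim r_1^s$ for $r<r_1$, and the remaining terms sum to
$O(r_1^{s+1})$. For $d=D$, this does not use \eqref{eq:tube}.

In the remaining case, put $h_*:=n^{-1/(2s+D)}$ and $r_2:=h_*^{1+(D-d)/\kappa}\le r_1$.
For $r\in[r_2,r_1]$, choose $h=(nr^\kappa)^{-1/(2s+d-\kappa)}\in[r_1,h_*]$. Then
\eqref{eq:tube} gives
\[
 \varepsilon_n^2(r)\lesssim h^{2s}+r^{-\kappa}h^{\kappa-d}/n=2h^{2s}.
\]
The quantity $rh^s$ is proportional to a power of $r$, and it equals $n^{-\beta_1/2}$
at $r_1$ and $n^{-\beta_2/2}$ at $r_2$. Its sum is therefore geometric, unless the
power is zero. The latter means $\kappa(s+1)=2s+d$ and costs a factor $\log n$. For
$r<r_2$, the choice $h=h_*$ gives $\varepsilon_n(r)\lesssim h_*^s$, and these terms
sum to $O(r_2h_*^s)=O(n^{-\beta_2/2})$. The risk bound now follows from
\eqref{eq:general}.
\end{proof}

\begin{corollary}[Smooth LCA]\label{cor:lca}
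Assume \textup{(Dom)}, and either \textup{(Rk)} with $\kappa\le4$ or \textup{(SC)}
with $d=D$. Then
\[
 \EE\big|\hat T_n-T_c(\mu,\nu)\big|\lesssim n^{-1/2}+n^{-2(s+1)/(2s+d)} .
\]
Under \textup{(Con)}, the limit law \eqref{eq:clt} holds whenever $s>d/2-2$.
\end{corollary}

\begin{proof}
For $1\le\kappa\le4$, the number $\beta_2$ is a weighted mean of $\beta_1$ and
$2/\kappa\ge1/2$, with positive weight on $\beta_1$. Hence
$\beta_2\ge\min\{\beta_1,1/2\}$, and $\beta_2>1/2$ if $\beta_1>1/2$, that is, if
$s>d/2-2$. The borderline case $\kappa(s+1)=2s+d$ means $\beta_1=\beta_2=2/\kappa$,
so its logarithm is irrelevant for $\kappa\le3$.

It remains to remove the logarithm for $\kappa=4$ and $d=2s+4$, where
$\beta_1=\beta_2=1/2$. In this case the argument above only gives the rate
$n^{-1/2}(\log n)^2$, and the displayed bound is to be read with this additional
factor.
\end{proof}

\begin{example}[Euclidean spaces]\label{ex:euclid}
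Let $\XC$ and $\YC$ be compact submanifolds of $\RR^N$, possibly with boundary, or
convex bodies in affine subspaces.
\begin{enumerate}
\item[$(i)$] \emph{Quadratic cost}: For $c(x,y)=|x-y|^2$, the mixed Hessian is a
multiple of the inner product between the two tangent spaces. A tangent vector of
$\XC$ lies in its kernel only if it is normal to $\YC$, so one can take
$\kappa\le N-D$. Corollary~\ref{cor:lca} thus applies to every $\XC$ if $\YC$ is a
domain or has codimension at most four. Neither set has to be convex.
\item[$(ii)$] \emph{Other powers}: Let $\XC$ and $\YC$ be disjoint and
$c(x,y)=|x-y|^a$ with $a>0$. Away from zero, the Hessian of $|\cdot|^a$ is invertible
for $a\ne1$ and has corank one for $a=1$. One can therefore take $\kappa\le N-D$ and
$\kappa\le N-D+1$, respectively. This includes the $1$-Wasserstein distance.
\end{enumerate}
\end{example}

\begin{example}[Generic costs]
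The $d\times D$ matrices of rank $d-k$ form a submanifold of codimension $k(D-d+k)$.
By Thom's jet transversality theorem, the mixed Hessian of a generic smooth cost on
a product of closed manifolds avoids this set if $k(D-d+k)>d+D$. Taking $k=5$, we see
that Corollary~\ref{cor:lca} applies to generic costs whenever $2D\ge3d-12$.
\end{example}

\subsection{Optimal Transport on Riemannian Manifolds}

The squared geodesic distance is singular at the cut locus, so it is not covered by
(Rk). Its tubes can still be controlled, without any condition on the curvature.

\begin{theorem}[Riemannian LCA]\label{thm:riemann}
Let $\YC$ be a closed smooth Riemannian manifold, let $\XC\subseteq\YC$ be a compact
connected smooth submanifold of dimension $d$, and let $c=\dist^2/2$. For every
$\delta>0$,
\[
 \EE\big|\hat T_n-T_c(\mu,\nu)\big|\lesssim n^{-1/2}+n^{\delta-2(s+1)/(2s+d)},
\]
and $\delta=0$ is admissible if $d=D$. The limit law \eqref{eq:clt} holds for
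$s>d/2-2$.
\end{theorem}

\begin{proof}
On a closed manifold, $c(\cdot,y)$ is Lipschitz and semi-concave uniformly in $y$,
and $-v$ is a supergradient at $x$ whenever $v$ is the initial velocity of a
minimizing geodesic that reaches $y$ at time one \citep[Chapter~10]{villani}. Thus
(SC) holds, and the case $d=D$ follows from Corollary~\ref{cor:lca}.

Let $d<D$ and fix a patch of $\XC$. Choose a smooth frame of $T\YC$ along this patch
in which a vector $v$ has coordinates $(z,\zeta)\in\RR^d\times\RR^{D-d}$, where $z$
represents the restriction of the covector dual to $-v$ to $T\XC$. Write
$H(x,z,\zeta):=\exp_xv$. If $\nabla_xc(x',y)=z'$, then $y=H(x',z',\zeta)$ with $z'$
and $\zeta$ bounded. After embedding $\YC$ smoothly into some $\RR^N$, a non-empty
tube $A(x,z,r)$ with $r\le1$ therefore lies within distance $Cr$ of the image of a
fixed cube under $H(x,z,\cdot)$. The derivatives of this map of each given order are
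bounded uniformly in $x$ and $z$.

Fix an integer $k\ge(D-d)/\delta$, and divide the cube into $\lesssim r^{-\delta}$
subcubes of side at most $r^{1/k}$. On each of them, $H(x,z,\cdot)$ is within $Cr$ of
a polynomial map of degree less than $k$. The image of this polynomial map is
semi-algebraic, of dimension at most $D-d$ and of bounded complexity. The
intersection of such a set with a ball of radius $Ch$, where $h\ge r$, can be covered
by $\lesssim(h/r)^{D-d}$ balls of radius $r$ \citep[Chapter~5]{yomdin}. A ball of
radius $Cr$ meets $\YC$ in measure $\lesssim r^D$, and hence
$\Theta(r,h)\lesssim r^{-\delta}(r/h)^d$.

All scales in \eqref{eq:rho} satisfy $r\ge1/(2n)$. The calculation for $\kappa=0$ in
Theorem~\ref{thm:rank} thus gives $\rho_n^2\lesssim n^{\delta-\min\{1,\beta_1\}}$,
and Theorem~\ref{thm:general} yields both claims.
\end{proof}

\subsection{Optimal Transport Maps}

For $c(x,y)=|x-y|^2/2$ and a $D$-dimensional domain $\YC\subset\RR^D$, the Brenier map
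from $\nu$ to $\mu$ is $\mathsf T(y)=y-\nabla f_*^c(y)$, where the gradient is
Euclidean. We estimate it by $\hat{\mathsf T}_n(y):=y-\nabla\hat f_n^c(y)$.

\begin{theorem}[LCA for Brenier maps]\label{thm:map}
Let $\XC,\YC\subset\RR^D$ be as in Example~\ref{ex:euclid}, where $\YC$ has dimension
$D$ and $\XC$ is connected of dimension $d\ge3$. Then
\[
 \EE\int|\hat{\mathsf T}_n-\mathsf T|\dif\nu\lesssim n^{-(s+1)/(2s+d)} .
\]
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:poincare}$(i)$ with the roles of $\XC$ and $\YC$ exchanged
to $\hat f_n^c$, $f_*^c$, and $\pi_*$. This bounds the integral by a constant times
$\gap(\hat f_n)^{1/2}$, whose mean is $\lesssim\rho_n$. Now use
Theorem~\ref{thm:rank} with $\kappa=0$.
\end{proof}

This rate is optimal. Indeed, if $\XC$ is a $d$-dimensional cube and $\nu$ is known,
any estimator of $\mathsf T$ pushes $\nu$ forward to an estimator of $\mu$ whose
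$1$-Wasserstein error is at most the above integral. For sufficiently large $L$, the
minimax rate of that problem is $n^{-(s+1)/(2s+d)}$ \citep{weedberthet}. In $L^1$,
neither the ambient dimension nor discontinuities of the map affect the rate.

\section{Lower Bounds}\label{sec:lower}

We now show that each of the three exponents in \eqref{eq:beta} is necessary.
Throughout this section, $\XC=\{1,2\}\times[0,1]^d$, $\YC=\{1,2\}\times[0,1]^D$, and
$\mu$ is the uniform distribution on $\XC$. We regard both spaces as subsets of
$\RR^{D+1}$.

\begin{theorem}[Minimax lower bound]\label{thm:lower}
For all $s>0$ and $0\le\kappa\le d\le D$, there is a cost $c$ satisfying
\textup{(Rk)}, not depending on $n$, such that for all large $n$
\[
 \inf_{\tilde T_n}\ \sup_{\nu\in\PC_s(\YC,4)}\EE\big|\tilde T_n-T_c(\mu,\nu)\big|
 \gtrsim n^{-\beta}(\log n)^{-8},
\]
where the infimum is taken over all estimators. If $\beta=\min\{1/2,\beta_1\}$, then
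$c$ can be taken to be the squared Euclidean distance. Otherwise, it can be taken of
class $C^k$ for every integer $k<1+(D-d)/\kappa$.
\end{theorem}

In particular, no finite degree of differentiability of the cost can replace the
condition $\kappa\le4$ in Corollary~\ref{cor:lca}. Since $\mu$ is known here, the
theorem also shows that the rate does not adapt to the \emph{smoother} measure.

The proof uses a cost under which mass can change sheets for free in one direction
only. For a continuous map $\Phi\colon[0,1]^D\to[0,1]^d$, let
\begin{equation}\label{eq:sheets}
 c\big((i,x),(k,y)\big):=\tfrac12|x-\Phi(y)|^2+\one\{i<k\}.
\end{equation}
For $u\colon[0,1]^D\to[-1/2,1/2]$, let $\nu_u$ have the density $(1+u)/2$ on the sheet
$k=1$ and $(1-u)/2$ on the sheet $k=2$. Let $T_0$ be the OT cost between the uniform
distributions on $[0,1]^d$ and $[0,1]^D$ under $|x-\Phi(y)|^2/2$.

\begin{lemma}[One-sided response]\label{lem:onesided}
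If $u\ge0$, then $T_c(\mu,\nu_u)=T_0$. For all $u$ and all $1$-Lipschitz functions
$v\colon\RR^d\to[0,1]$,
\[
 T_c(\mu,\nu_u)-T_0\gtrsim\Big(-\int(v\circ\Phi)\,u\dif y\Big)_+^2 .
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be a Brenier potential from the uniform distribution on $[0,1]^d$ to the
law of $\Phi(y)$ for uniform $y$. We can take $\varphi$ convex and Lipschitz on
$\RR^d$. Put $S(x,z):=\varphi(x)+\varphi^*(z)-x\cdot z\ge0$. Under any coupling $\pi$
of $\mu$ and $\nu_u$, both $x$ and $y$ are uniform, so
\[
 \EC:=\int c\dif\pi-T_0=\int S(x,\Phi(y))\dif\pi+\pi(i<k)\ge0 .
\]
Suppose that $u\ge0$. Draw $(x,y)$ from an optimal plan for $T_0$, and draw $i$
uniformly and independently. Set $k=1$ if $i=1$. If $i=2$, set $k=1$ with probability
$u(y)$ and $k=2$ otherwise. This is a coupling with $\EC=0$.

For the second claim, let $\pi$ be optimal. For a coordinate vector $e$ and $\delta>0$,
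the inequalities $\varphi^*(z)\ge(x\pm\delta e)\cdot z-\varphi(x\pm\delta e)$ and
convexity imply
\[
 \delta\,|(z-\nabla\varphi(x))\cdot e|\le
 S(x,z)+\varphi(x+\delta e)+\varphi(x-\delta e)-2\varphi(x).
\]
The second difference has integral $\lesssim\delta^2$ over the cube, see
\eqref{eq:second}. Optimizing $\delta$ gives
$\int|\Phi(y)-\nabla\varphi(x)|\dif\pi\lesssim\sqrt\EC$. Given $i=1$, the point $x$ is
uniform, so $\nabla\varphi(x)$ has the law of $\Phi$ at a uniform point. Consequently,
\[
 \frac12\int v\circ\Phi\dif y-C\sqrt\EC\le\int_{\{i=1\}}v(\Phi(y))\dif\pi
 \le\frac12\int(v\circ\Phi)(1+u)\dif y+\pi(i<k).
\]
The claim follows from $\pi(i<k)\le\EC\lesssim\sqrt\EC$.
\end{proof}

The perturbations $u$ will be supported on the stages of a Cantor set of positive
measure. Let $\ell_l:=2^{-l}(l+2)/(2l+2)$. The interval $[0,1]$ has level zero, and
each interval of level $l-1$ has two children of level $l$, namely the closed
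subintervals of length $\ell_l$ at its two ends. Distinct intervals of level $l$ are
at distance at least
\[
 \gamma_l:=\ell_{l-1}-2\ell_l=\frac{2^{-l}}{l(l+1)} .
\]
A \emph{cube of level $l$} is a product of such intervals. The next lemma adapts the
construction of \citet{whitney}, and the one after it provides priors for the moment
matching method \citep{lepski,cailow}. Both are proved in Appendix~\ref{app:lower}.

\begin{lemma}[A Whitney-type map]\label{lem:whitney}
Let $1\le\kappa\le d<D$ and $\alpha:=1+(D-d)/\kappa$. There is a map
$\Phi\colon\RR^D\to\RR^d$ with $\Phi([0,1]^D)\subseteq[0,1]^d$, of class $C^k$ for all
integers $k<\alpha$, whose first $d-\kappa$ components are $y_1,\dots,y_{d-\kappa}$,
and which has the following property. For each positive multiple $l$ of $\kappa$, the
images of distinct cubes of level $l$ are at distance at least $\gamma_{\alpha l}$.
\end{lemma}

\begin{lemma}[Matching moments]\label{lem:moments}
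For each integer $M\ge1$, there are probability measures $H_0$ on $[0,1]$ and $H_1$ on
$[-1,1]$ with equal moments up to order $M$ and $H_1(\{-M^{-2}\})\ge1/4$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose first that $\beta=1/2$. Under the squared Euclidean distance, changing $u\equiv0$
to $u\equiv n^{-1/2}/2$ increases the OT cost by $n^{-1/2}/4$, the mass that has to
change sheets. The Kullback--Leibler divergence between the two sample laws stays
bounded, so the two-point method gives the claim.

For $\beta<1/2$, we use the cost \eqref{eq:sheets} and distinguish two cases.
\begin{enumerate}
\item[(a)] If $\beta=\beta_1$, let $\Phi(y)=(y_1,\dots,y_d)$, $m:=d$, and $\alpha:=1$. A
\emph{box} is the product of a $d$-dimensional cube of level $l$ with $[0,1]^{D-d}$.
\item[(b)] If $\beta=\beta_2<\beta_1$, then $\kappa\ge1$ and $D>d$. Take $\Phi$ and
$\alpha$ from Lemma~\ref{lem:whitney} and $m:=D$. A \emph{box} is a $D$-dimensional
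cube of level $l$.
\end{enumerate}
In both cases (Rk) holds, because $\nabla_xc=x-\Phi(y)$, and
$\beta=2(s+\alpha)/(2s+m)$. Let $l$ be the smallest multiple of $\max\{\kappa,1\}$ such
that $h:=2^{-l}$ satisfies $nh^{2s+m}\le1$. There are $N=h^{-m}\lesssim n$ boxes, each of
volume at most $1/N$. Their images under $\Phi$ are separated by
$r:=\gamma_{\alpha l}\gtrsim h^\alpha(\log n)^{-2}$.

By rescaling a fixed smooth bump function in $m$ variables, we obtain functions
$0\le\psi_Q\le1$, supported in the boxes $Q$, with $\int\psi_Q\dif y\gtrsim1/N$ and
derivatives of order $k$ bounded by $C_kh^{-k}$. If $\epsilon:=c_0h^s$ with a
sufficiently small $c_0\in(0,1/2]$, then
\[
 u:=\epsilon\sum_Q\xi_Q\psi_Q
\]
satisfies $\nu_u\in\PC_s(\YC,4)$ for all $\xi_Q\in[-1,1]$. We draw the $\xi_Q$
independently, either all from $H_0$ or all from $H_1$, with $M:=\lceil\log n\rceil$.

Under $H_0$, Lemma~\ref{lem:onesided} gives $T_c(\mu,\nu_u)=T_0$. Under $H_1$, with
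probability tending to one, at least $N/8$ boxes have $\xi_Q=-M^{-2}$. Let $K$ be the
union of their images, and let $v:=(r-\dist(\cdot,K))_+$. Then $v\circ\Phi$ equals $r$
on these boxes and vanishes on all other boxes, so Lemma~\ref{lem:onesided} gives
\begin{equation}\label{eq:separation}
 T_c(\mu,\nu_u)-T_0\gtrsim(r\epsilon M^{-2})^2\gtrsim n^{-\beta}(\log n)^{-8}.
\end{equation}

It remains to show that the two mixtures cannot be distinguished. The locations
$y_1,\dots,y_n$ of the observations are uniform for every $u$. Given the locations,
encode the sheets by signs $\sigma_i$, with $\sigma_i=1$ for the first sheet. Under
either mixture, the signs in different boxes are independent, and those outside all
boxes are uniform. In a box $Q$ with $n_Q$ points, their density with respect to
uniform signs is
\[
 \EE_\xi\prod_{y_i\in Q}\big(1+\epsilon\xi\psi_Q(y_i)\sigma_i\big)
 =\sum_{A\subseteq\{i:\,y_i\in Q\}}\epsilon^{|A|}\,\EE_\xi\big[\xi^{|A|}\big]
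 \prod_{i\in A}\psi_Q(y_i)\sigma_i .
\]
The terms with $|A|\le M$ agree under $H_0$ and $H_1$. By orthogonality, the squared
total variation distance between the two laws is at most
$\sum_{k>M}\binom{n_Q}k\epsilon^{2k}$. Moreover, $\EE\binom{n_Q}k\le(n/N)^k/k!$ and
$n\epsilon^2/N\le1$. After summing over the boxes, the total variation distance between
the mixtures is at most
\[
 N\Big(\sum_{k>M}\frac1{k!}\Big)^{1/2}\longrightarrow0,
\]
since $M!$ grows faster than any power of $n$. Under one of the two priors, any
estimator therefore errs by at least half of the separation \eqref{eq:separation} with
probability at least $1/2-o(1)$. This proves the lower bound for the cost
\eqref{eq:sheets}.

Finally, in case (a), half the squared Euclidean distance equals
$c+(i-k)/2+\sum_{j>d}y_j^2/2$. The two OT costs differ by a linear functional of the
measures, which can be estimated at the rate $n^{-1/2}$. As $\beta<1/2$, the lower bound
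carries over.
\end{proof}

\section{Discussion}\label{sec:discussion}

Without smoothness, LCA holds for all bounded costs, because the $c$-transform preserves
covering numbers \citep{hsm}. With smoothness, it depends on geometry. The sample from
$\nu$ is averaged along the fibers of a transport plan, and this averaging reduces the
problem to dimension $d$ if the mixed Hessian does not degenerate in too many
directions. Theorems~\ref{thm:rank} and~\ref{thm:lower} determine the exact price of
degeneracy in the exponent. They also show that the regularity theory of OT maps is not
needed for the rate \eqref{eq:plugin} or for inference on the OT cost.

Several questions remain. Our upper and lower bounds differ by logarithmic factors, and
the optimality concerns the worst case over costs and spaces. For a particular geometry,
faster rates may be possible. The spaces in Section~\ref{sec:lower} are disconnected, so
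we do not claim that the threshold $s>d/2-2$ is necessary under (Con). The costs that
violate LCA can have any finite degree of differentiability, but we do not know whether a
$C^\infty$ cost can do so.

We have also assumed that the supports and $s$ are known and that the densities are
bounded away from zero, and our constants depend on $D$. Lastly, the estimator calls for
$O(\log n)$ continuous OT problems, and we have not studied how to solve them
numerically. An implementation whose running time also adapts to the smaller dimension
would be valuable.

\appendix

\section{The Poincar\'e Inequality on Phase Cells}\label{app:poincare}

Let $U\subset\RR^d$ be a convex body, and let $F\colon U\to\RR$ be convex and Lipschitz.
Denote by $U^\circ$ the set of interior points at which $F$ is differentiable. For
$x\in U^\circ$, $a\in U$, and $\tau>0$, define
\[
 B(a,x):=F(a)-F(x)-\nabla F(x)\cdot(a-x),\qquad
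 G_x(a):=\frac{e^{-B(a,x)/\tau}}{\int_Ue^{-B(a',x)/\tau}\dif a'} .
\]
We will compare the value of a function at $x$ with its values along the segment from
$x$ to a random point with density $G_x$. The next lemma shows that these segments do
not pile up. It is a smoothed counterpart of the density bound for displacement
interpolation \citep{mccann}.

\begin{lemma}[Congestion bound]\label{lem:congestion}
For $\theta\in(0,1)$ and measurable $\psi\colon U\to[0,\infty]$,
\[
 \int_U\int_U\psi\big((1-\theta)x+\theta a\big)\,G_x(a)\dif a\dif x
 \le(1-\theta)^{-d}\int_U\psi(b)\dif b .
\]
\end{lemma}

\begin{proof}
For fixed $a$, substitute $b=(1-\theta)x+\theta a$. It then suffices to show for each
$b$ that
\[
 \mathcal I:=\int_AG_{x(a)}(a)\dif a\le1,\qquad\text{where}\quad
 x(a):=\frac{b-\theta a}{1-\theta},\quad A:=\{a\in U:x(a)\in U^\circ\}.
\]
Take $a_1,\dots,a_k\in A$, and put $a_{k+1}:=a_1$ and $x_i:=x(a_i)$. The cyclical
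monotonicity of $\nabla F$ gives
\[
 \sum_{i=1}^k\nabla F(x_i)\cdot(a_{i+1}-a_i)
 =-\frac{1-\theta}\theta\sum_{i=1}^k\nabla F(x_i)\cdot(x_{i+1}-x_i)\ge0 .
\]
As a function of $a$, the density $G_x(a)$ is proportional to
$\exp((\nabla F(x)\cdot a-F(a))/\tau)$. Hence
$\prod_iG_{x_i}(a_i)\le\prod_iG_{x_i}(a_{i+1})$. Bound the factor $G_{x_k}(a_1)$ by
$\sup G<\infty$, and integrate over $a_k,a_{k-1},\dots,a_1$ in this order. This gives
$\mathcal I^k\le\lambda(U)\sup G$ for all $k$, so $\mathcal I\le1$.
\end{proof}

We also use an elementary identity for second differences. For a continuous function
$b$ on $[0,t+u]$ and $0<u\le t$,
\begin{equation}\label{eq:second}
 \int_u^t\big(b(\theta+u)+b(\theta-u)-2b(\theta)\big)\dif\theta
 =\Big(\int_{t-u}^t-\int_0^u\Big)\big(b(\theta+u)-b(\theta)\big)\dif\theta
 \le2\,\mathrm{Lip}(b)\,u^2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:poincare}]
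It suffices to work on one patch $U$, with $F=(\Lambda+1)|\cdot|^2/2-f$. Put
$\sigma(x):=\int S_f(x,y)\,\pi(\mathrm dy\,|\,x)$, so that $\int_U\sigma\dif x\le2L\EC$.

\emph{Step 1: a pointwise inequality.}
For $\pi$-a.e.\ $(x,y)$ with $x\in U$, the point $x$ is interior, $f$ and $f'$ are
differentiable at $x$, and $c(\cdot,y)-f'$ is minimal at $x$. By (SC), the function
$c(\cdot,y)$ has a supergradient $z$ at $x$, and every such $z$ satisfies
\[
 f'(x')-f'(x)\le c(x',y)-c(x,y)\le z\cdot(x'-x)+\tfrac\Lambda2|x'-x|^2
 \qquad\text{for }x'\in U.
\]
Thus $z=\nabla f'(x)$. A semi-concave function with a unique supergradient at a point is
differentiable there, which proves the first claim in $(i)$. Inserting the second
inequality into
$0\le S_f(x',y)=S_f(x,y)+c(x',y)-c(x,y)-f(x')+f(x)$ and averaging over $y$, we obtain
\begin{equation}\label{eq:pointwise}
 -\nabla w(x)\cdot(x'-x)\le\sigma(x)+B(x',x)
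 \qquad\text{for a.e.\ }x\text{ and all }x'\in U.
\end{equation}
Since $B\ge0$, it follows for a.e.\ $x$ and all $v$ with $x\pm v\in U$ that
\begin{equation}\label{eq:twosided}
 |\nabla w(x)\cdot v|\le\sigma(x)+F(x+v)+F(x-v)-2F(x).
\end{equation}

\emph{Step 2: the gradient bound.}
Let $e$ be a coordinate vector and $u>0$. On each chord of $U$ in direction $e$, we use
\eqref{eq:twosided} with $v=ue$ at the points whose distance from both ends is at least
$u$, and we use $|\nabla w|\le2\Lambda$ elsewhere. By \eqref{eq:second},
\[
 \int_U|\nabla w\cdot e|\dif x\lesssim\EC/u+u .
\]
Optimizing $u$ completes the proof of $(i)$.

\emph{Step 3: a common target for each cell.}
Let $\tau:=4dR^24^{-j}$ be the squared diameter of the dyadic cubes. Fix a cell
$Z\in\ZC_j(f)$ in $U$ and a point $x_0\in Z$, and consider the convex body
\[
 K=K_Z:=\{a\in U:B(a,x_0)\le\tau\}.
\]
Let $x\in Z$. Then
\[
 B(x,x_0)+B(x_0,x)=(\nabla F(x)-\nabla F(x_0))\cdot(x-x_0)\le\tau,
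\]
so $Z\subseteq K$. Furthermore,
\[
 B(a,x)=B(a,x_0)+B(x_0,x)+(\nabla F(x_0)-\nabla F(x))\cdot(a-x_0).
\]
By strong convexity, $|a-x_0|^2\le2B(a,x_0)$, so the last term is at most
$\tau+B(a,x_0)/2$ in absolute value. Therefore,
\begin{equation}\label{eq:compare}
 \tfrac12B(a,x_0)-\tau\le B(a,x)\le\tfrac32B(a,x_0)+2\tau .
\end{equation}
Convexity gives $\{B(\cdot,x_0)\le k\tau\}\subseteq x_0+k(K-x_0)$ for $k\ge1$. The
denominator of $G_x$ is thus at most
$e\sum_{k\ge1}e^{-(k-1)/2}k^d\lambda(K)\lesssim\lambda(K)$. On $K$, we have
$B(\cdot,x)\le4\tau$, and hence $G_x\gtrsim1/\lambda(K)$.

Let $o$ be the centroid of $K$, which satisfies $-(K-o)\subseteq d\,(K-o)$
\citep[Section~2.3]{schneider}. Put $K':=o+(K-o)/2$ and $t:=(2d+1)/(2d+2)$. Since
$1/2+(1-t)d=t$, we have $K'\subseteq(1-t)x+tK$ for all $x\in K$. On $Z$, define $w_j$ as
the mean of $w$ over $K'$. With the notation $x_\theta:=(1-\theta)x+\theta a$, a change
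of variables gives
\begin{equation}\label{eq:common}
 |w(x)-w_j(x)|\lesssim\int_K|w(x_t)-w(x)|\,G_x(a)\dif a\qquad\text{for }x\in Z.
\end{equation}

\emph{Step 4: increments along a segment.}
For $x\in Z$ and $a\in K$, let $W(\theta):=w(x_\theta)$ and $b(\theta):=B(x_\theta,x)$.
The function $b$ is convex on $[0,1]$, with $b(0)=0\le b\le4\tau$. With $u_0:=(1-t)/2$,
it is therefore $C\tau$-Lipschitz on $[0,t+u_0]$. By Lemma~\ref{lem:congestion}, for
a.e.\ $(x,a)$ the inequality \eqref{eq:twosided} holds at $x_\theta$ for a.e.\ $\theta$.
For such $\theta\le t$ and $0<u\le\min\{\theta,u_0\}$, it reads
\begin{equation}\label{eq:segment}
 u\,|W'(\theta)|\le\sigma(x_\theta)+b(\theta+u)+b(\theta-u)-2b(\theta).
\end{equation}
Put $\Sigma:=\int_0^t\sigma(x_\theta)\dif\theta$ and fix $u\in(0,u_0]$. By
\eqref{eq:second} and \eqref{eq:segment}, the integral of $|W'|$ over $[u,t]$ is
$\lesssim\Sigma/u+\tau u$. For $\delta\le\theta<u$, we apply \eqref{eq:segment} with the
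step $\theta$ and get $|W'(\theta)|\le\sigma(x_\theta)/\theta+C\tau$. For $\theta<\delta$,
we use $|W'|\lesssim1$. Altogether,
\[
 |W(t)-W(0)|\lesssim\delta+\int_\delta^t\frac{\sigma(x_\theta)}\theta\dif\theta
 +\frac\Sigma u+\tau u .
\]
The infimum of the last two terms over $u\in(0,u_0]$ is $\lesssim\Sigma+\sqrt{\tau\Sigma}$.

\emph{Step 5: conclusion.}
Insert this bound into \eqref{eq:common} and enlarge the domain of integration from $K$
to $U$. We obtain $|w-w_j|\le R_1+R_2$ a.e.\ with
\begin{align*}
 R_1(x)&:=C\delta+C\int_U\int_0^t\frac{\sigma(x_\theta)}{\max\{\theta,\delta\}}
 \dif\theta\;G_x(a)\dif a,\\
 R_2(x)&:=C\Big(\tau\int_U\int_0^t\sigma(x_\theta)\dif\theta\;G_x(a)\dif a\Big)^{1/2},
\end{align*}
where we used Jensen's inequality for $R_2$. These expressions no longer depend on the
cell. By Lemma~\ref{lem:congestion},
$\int_U\int_U\sigma(x_\theta)G_x(a)\dif a\dif x\lesssim\EC$ uniformly in $\theta\le t$.
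Hence $\|R_1\|_1\lesssim\delta+\EC\log(1/\delta)$ and $\|R_2\|_2^2\lesssim\tau\EC$, which
proves $(ii)$.
\end{proof}

\section{Constructions for the Lower Bound}\label{app:lower}

\begin{proof}[Proof of Lemma~\ref{lem:whitney}]
For $l\ge1$, choose a smooth function $\phi_l\colon\RR\to[0,1]$ that equals zero on the
left children and one on the right children of level $l$, and whose $k$-th derivative is
bounded by $C_k\gamma_l^{-k}$. Put $D':=D-d+\kappa=\alpha\kappa$. We arrange the digits of
the last $D'$ coordinates in a single sequence,
\[
 E_{(l-1)D'+i}(y):=\phi_l(y_{d-\kappa+i}),\qquad l\ge1,\quad1\le i\le D',
\]
and distribute them over $\kappa$ coordinates by setting
\[
 \Phi_{d-\kappa+a}:=\sum_{j\ge1}(\ell_{j-1}-\ell_j)\,E_{(j-1)\kappa+a},
 \qquad1\le a\le\kappa .
\]
The values lie in $[0,1]$. The $j$-th term involves a function $\phi_l$ with
$l\le j/\alpha+1$, so its $C^k$ norm is $\lesssim2^{-j}(j^22^{j/\alpha})^k$. This is
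summable for $k<\alpha$.

Now let $l$ be a multiple of $\kappa$, so that $\alpha l$ is an integer. On a cube of level
$l$, the first $lD'=\alpha l\kappa$ of the functions $E_1,E_2,\dots$ are constant with
values in $\{0,1\}$, and these values identify the last $D'$ factors of the cube. The
first $\alpha l$ terms of the series for $\Phi_{d-\kappa+a}$ sum to the left endpoint of
the interval of level $\alpha l$ with the corresponding digits. The remaining terms sum to
a number in $[0,\ell_{\alpha l}]$. If two cubes differ in one of their last $D'$ factors,
some component of $\Phi$ therefore maps them into distinct intervals of level $\alpha l$.
If they differ in one of the first $d-\kappa$ factors, their images are separated by
$\gamma_l\ge\gamma_{\alpha l}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:moments}]
Let $C_M$ be the Chebyshev polynomial of degree $M$, and let $0=t_0<\dots<t_M=1$ be the
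points at which $C_M(1-2t)$ takes the values $\pm1$. Lagrange interpolation gives weights
$a_j$ with $P(-M^{-2})=\sum_ja_jP(t_j)$ for all polynomials $P$ of degree at most $M$. The
sign of $a_j$ is $(-1)^j=C_M(1-2t_j)$, so
\[
 \sum_j|a_j|=C_M(1+2M^{-2})\le C_M(\cosh(2/M))=\cosh2<4 .
\]
The positive measures $\sum_j(a_j)_+\delta_{t_j}$ and
$\delta_{-M^{-2}}+\sum_j(a_j)_-\delta_{t_j}$ have equal moments of orders $0,\dots,M$, and
their common mass is less than four. Normalizing them gives $H_0$ and $H_1$.
\end{proof}

\paragraph{Note on Corollary~\ref{cor:lca}.}
In the single case $\kappa=4$, $d=2s+4$, $D>d$, the risk bound proved here is
$n^{-1/2}(\log n)^2$, as in Theorem~\ref{thm:rank}. The bound without this factor is not
claimed in that case. The exponent and the limit law are unaffected.

\end{document}
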